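# Uniqueness and nondegeneracy of positive solutions of anisotropic nonlocal equations with integer powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the positive decaying solutions of $(-\Delta_x)^\alpha u-\Delta_yu+u=u^p$ in all dimensions, for all $\alpha\in(0,1)$ and all integers $p\ge2$. For subcritical $p$ there is exactly one solution up to translation, and it is nondegenerate. Otherwise there is none. No minimality, Morse index or symmetry assumption is made. The theorem also holds for every nondegenerate symmetric stable operator, including the fractional Laplacian, for $-\Delta+(-\Delta)^s$, and for fractional Hartree equations. We also prove a Liouville theorem of Gidas–Spruck type for anisotropic operators. The method is to compare two solutions $u,w$ through positive semidefiniteness of the kernel $u(x+y)w(x-y)$.

## 1. Introduction

Felmer and Wang [FW] proved decay estimates, and symmetry in $x$ and in $y$, for positive decaying solutions of equations such as
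$$(-\Delta_x)^\alpha u-\Delta_yu+u=u^p\qquad\text{in }\mathbb R^N\times\mathbb R^M.\tag{1}$$
For the Laplacian, symmetry reduces the problem to an ODE, and this leads to Kwong's uniqueness theorem [Kw]. Solutions of (1) depend on two radial variables, so neither ODE methods nor radial oscillation theory apply. For $N=M=1$ and $\alpha=\frac12$, equation (1) describes the solitary waves of the Benjamin–Ono–Zakharov–Kuznetsov (BO–ZK) equation [EPB] and of the half-wave Schrödinger equation [BIK].

### Previous results

To my knowledge, the best uniqueness results are the following.

* **Equation (1).** Uniqueness and nondegeneracy of ground states were raised as open problems in [BIK]. Gou, Hajaiej and Stefanov [GHS] proved both for least-energy solutions with $N=M=1$ and $\alpha$ close to $1$. For other $\alpha$, their uniqueness theorem assumes a nondegeneracy condition.
* **The fractional Laplacian $(-\Delta)^s$ in $\mathbb R^n$.** Frank–Lenzmann [FL] and Frank–Lenzmann–Silvestre [FLS] proved uniqueness and nondegeneracy of ground states, meaning positive solutions of Morse index one. Uniqueness among *all* positive solutions is known for $n=1$ in some cases. For $p=2$ see [AT, FaW]. Jiang, Zeng and Zhou [JZZ] cover $s\ge\frac13$, $p\le\frac{1+s}{1-s}$, except $(s,p)=(\frac12,3)$, and some $p\le\frac32$ for smaller $s$.
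* **The operator $-\Delta+(-\Delta)^s$.** For $n=1$, Su, Zhang and Zhang [SZZ] treat solutions of Morse index one, and all positive solutions if $s\ge\frac12$. For $n\ge2$, the results they report concern least-energy solutions with $s$ near $0$ or $1$.
* **Hartree nonlinearities.** For the Laplacian see [L1, FLZ, XZZ]. Chen, Guo, Wei and Yu [CGWY] treat ground states of the massless boson star equation in $\mathbb R^3$.

### Setting

We write $\hat u(\xi)=\int e^{-ix\cdot\xi}u\,dx$, and $b(D)$ for the Fourier multiplier with symbol $b$. A *Lévy symbol* on $\mathbb R^n$ is a function
$$\psi(\xi)=\xi\cdot B\xi+\int(1-\cos z\cdot\xi)\,\nu(dz),\qquad B\ge0,\quad\nu\ge0,\quad\int\min(1,|z|^2)\,d\nu<\infty .$$
Let $A=\psi(D)$, where $\psi$ is a Lévy symbol of one of two types.

* **(A1)** $\psi(\xi)>0$ for $\xi\neq0$, and $\psi(t^E\xi)=t\psi(\xi)$ for all $t>0$, where $E=\operatorname{diag}(e_1,\dots,e_n)$ and $e_j>0$.
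* **(A2)** $\psi(\xi)=a|\xi|^2+b|\xi|^{2s}$ with $a,b>0$ and $0<s<1$. Here we set $E=\frac12I$.

Put $\tau=\operatorname{tr}E$ and $m=1+\psi$. We study
$$Au+u=f(u)\quad\text{in }\mathbb R^n,\qquad f(u)=W(u)u,\tag{2}$$
for two nonlinearities.

* **(N1)** $W(u)=u^{p-1}$ with $p\ge2$ an integer. Set $\theta=\frac{p-1}{p+1}$.
* **(N2)** $W(u)=V*u^2$ with $V=|x|^{-\gamma}$ and $0<\gamma<n$. Set $p=3$ and $\theta=\frac\gamma{2n}$. In this case we assume that $E$ is a multiple of the identity.

The problem is *subcritical* if $\tau\theta<1$. The energy space $\mathcal H$ consists of the real functions with $\|u\|_{\mathcal H}=\|m(D)^{1/2}u\|_2<\infty$. Put
$$P(u)=\int|u|f(|u|),\qquad \mathcal R(u)=P(u)/\|u\|_{\mathcal H}^{p+1}.$$

A *positive solution* is a distributional solution $u\ge0$, $u\not\equiv0$, of (2) that is bounded and tends to zero at infinity. In case (N2) we also require $u\in L^2$. In the subcritical case this includes every nonzero nonnegative weak solution in $\mathcal H$ (Lemma 2).

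### Results

**Theorem 1.** *If $\tau\theta\ge1$, then (2) has no positive solution. If $\tau\theta<1$, it has a positive solution $Q$ with the following properties.*

1. *Every positive solution is a translate of $Q$.*
2. *$Q$ is smooth and even, $Q>0$, and $\hat Q>0$.*
3. *The maximizers of $\mathcal R$ are exactly the functions $cQ(\cdot-a)$ with $c\ne0$.*
4. *The operator $L=A+1-f'(Q)$ on $L^2$ has Morse index one, and*
$$\ker L=\operatorname{span}\{\partial_1Q,\dots,\partial_nQ\}.$$

**Theorem 2.** *Assume (A1), and let $p\ge2$ be an integer with $\tau\frac{p-1}{p+1}<1$. Then the only bounded nonnegative distributional solution of $Au=u^p$ in $\mathbb R^n$ is $u=0$.*

The main new cases of Theorem 1 are these.

* Equation (1) has $\tau=\frac N{2\alpha}+\frac M2$. For integer $p\ge2$ it has a unique, nondegenerate positive solution if $(\frac N\alpha+M)(p-1)<2(p+1)$, and none otherwise. For $N=M=1$ and $\alpha=\frac12$ this gives $p=2,3,4$, which includes BO–ZK and the cubic half-wave Schrödinger equation. These cases are new even for least-energy solutions.
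* For $(-\Delta)^s$ and integer subcritical $p$, every positive solution is the ground state of [FL, FLS], in every dimension.
* For $-\Delta+(-\Delta)^s$, all $n$, all $s$ and all integer subcritical $p$ are covered.
* The equation $(-\Delta)^su+u=(|x|^{-\gamma}*u^2)u$ is covered in its whole subcritical range $0<\gamma<\min(n,4s)$.
* Stable operators with no hyperplane of symmetry are covered, although moving planes are unavailable for them.

Theorem 2 is known, for real $p$, when $A=-\Delta$ [GS] or $A=(-\Delta)^s$ [CLL], and its threshold is sharp for those operators. Our proof needs no Kelvin transform.

The proofs use in an essential way that $p$ is an integer. Noninteger powers are not treated, and no new result is claimed for $A=-\Delta$.

### Method

Write $u\prec w$ if $u(x+y)w(x-y)$ is a positive semidefinite kernel. For centered Gaussians this says that $w$ is at least as concentrated as $u$. The relation is preserved by products and by the resolvent of $A$. This allows us to construct, from any two solutions $u_1,u_2$, a solution $Q$ with $u_i\prec Q$. The relation forces an inequality between two energy ratios, with equality only for multiples of translates. The Pohozaev identity says that equality holds.

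Several ideas come from elsewhere. The doubling of variables in Lemma 6 is that of Ginibre's correlation inequality [Gi]. Deducing uniqueness from an ordering and the equality of one observable goes back to Lebowitz and Martin-Löf [LM]. The operator Perron–Frobenius argument in Section 5.2 is in the spirit of Lieb [L2]. The iteration in Lemma 4 is a standard nonlinear power method. Fourier positivity has been used for solitary waves in [Al, LS].

## 2. Preliminaries

Let $k_t$ be the even probability density with $\hat k_t=e^{-t\psi}$. Set
$$K_\omega=\int_0^\infty e^{-\omega t}k_t\,dt,\qquad \hat K_\omega=(\omega+\psi)^{-1},\qquad K=K_1 .$$
For both types of operator, $m(\xi)\ge c(1+|\xi|)^\sigma$ for some $\sigma>0$, and $\|k_t\|_\infty\le Ct^{-\tau}$. Hence
$$\|K\|_1=1,\qquad K\in L^r\quad\text{if }r\ge1\text{ and }\tau(1-1/r)<1.\tag{3}$$
Also $K>0$. In case (A1) this follows from $k_t(x)=t^{-\tau}k_1(t^{-E}x)$, since $k_1$ is continuous and $k_1(0)>0$. In case (A2), $k_t$ is a Gaussian convolved with a probability measure.

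By (3), Young's inequality and duality, $\mathcal H\subset L^\ell$ whenever $2\le\ell<\infty$ and $\tau(1-2/\ell)<1$. Put $q=2/(1-\theta)$. In the subcritical case $\mathcal H$ therefore embeds in $L^{\tilde q}$ for some $\tilde q>q$, and compactly in $L^q_{\rm loc}$. We also have
$$\|W(u)\|_{1/\theta}\le C\|u\|_q^{p-1},\qquad\|f(u)\|_{q'}\le C\|u\|_q^p.\tag{4}$$
In case (N2) this is the Hardy–Littlewood–Sobolev inequality.

The operator $A$ is bounded from $W^{2,r}$ to $L^r$ for $1\le r<\infty$. So (2) may be tested with $K*\varphi$ for $\varphi\in C_c^\infty$, and it is equivalent to $u=K*f(u)$.

**Lemma 1.** *The function $\kappa(\xi)=\frac d{dt}\big|_{t=0}\log m(e^{tE}\xi)$ satisfies $0\le\kappa<1$, and*
$$\kappa(\xi)=\int(1-\cos z\cdot\xi)J(z)\,dz$$
*for a probability density $J>0$.*

*Proof.* In case (A1), $\kappa=\psi/m=1-\hat K$, so $J=K$.

In case (A2), with $\lambda=|\xi|^2$,
$$1-\kappa=\frac1{1+\varphi(\lambda)},\qquad\varphi(\lambda)=\frac{a\lambda+sb\lambda^s}{1+c\lambda^s},\qquad c=(1-s)b .$$
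The function $\lambda^s/(1+c\lambda^s)$ is a composition of Bernstein functions. The function $\lambda/(1+c\lambda^s)$ is Bernstein because $\lambda/g(\lambda)$ is a complete Bernstein function whenever $g\not\equiv0$ is one [SSV, Prop. 7.1]. So $\varphi$ is Bernstein and $1/(1+\varphi)$ is completely monotone. The latter equals $1$ at $0$ and vanishes at infinity. By Bernstein's theorem, $1-\kappa$ is the Fourier transform of a mixture of Gaussian densities. ∎

**Lemma 2.** *Every positive solution $u$ is strictly positive and lies in $L^1\cap H^k$ for all $k$. Moreover $W(u)$ lies in $C_b^\infty$ and tends to zero at infinity. If $\tau\theta<1$, every nonzero nonnegative weak solution in $\mathcal H$ is a positive solution.*

*Proof.* In case (N2) write $V=V_1+V_2$, where $V_1\in L^1$ and $V_2\in C_b^\infty$ tends to zero at infinity. In both cases $W(u)$ is bounded and tends to zero. Thus $f(u)\le\frac12u+g$ with $g\ge0$ bounded and compactly supported. Iterating $u\le\frac12K*u+K*g$ gives
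$$u\le\sum_{j\ge0}2^{-j}K^{*(j+1)}*g\in L^1 .$$
Since $H^r\cap L^\infty$ is an algebra for $r\ge0$, $u\in H^r$ implies $f(u)\in H^r$, and then $u\in H^{r+\sigma}$. This gives the regularity of $u$ and $W(u)$. Strict positivity follows from $K>0$.

Now let $0\le u\in\mathcal H$ be a weak solution, and fix $\theta<\theta'<\min(1,1/\tau)$. By (3) and (4), $u\in L^\ell$ with $\ell\ge q$ implies $u=K*(W(u)u)\in L^{\tilde\ell}$, where $1/\tilde\ell=\max(0,1/\ell+\theta-\theta')$. After finitely many steps $u$ is bounded. Then $u=K*f(u)$ is uniformly continuous and square integrable, so it tends to zero. ∎

The derivative $f'(u)v$ equals $pu^{p-1}v$ in case (N1) and $W(u)v+2u\,V*(uv)$ in case (N2). It is a bounded self-adjoint operator on $L^2$, and $f'(u)u=pf(u)$. It depends continuously, in operator norm, on $u\in L^2\cap L^\infty$. For a positive solution, $\|1_{\{|x|>R\}}f'(u)\|_{L^2\to L^2}\to0$ as $R\to\infty$. In case (N2) these bounds follow from the splitting $V=V_1+V_2$.

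Define
$$\mathcal B(u,v)=\int m\,(\kappa-\tau\theta)\,\hat u\,\overline{\hat v}\,d\xi .$$

**Lemma 3 (Pohozaev identities).** *If $u$ is a positive solution, then $\mathcal B(u,u)=0$. If in addition $v\in L^2$ solves $m(D)v=f'(u)v$, then $\mathcal B(u,v)=0$.*

*Proof.* Let $u_t(x)=u(e^{tE}x)$. Then $f(u)(e^{tE}x)=e^{\beta t}f(u_t)(x)$, where $\beta=0$ in case (N1) and $\beta=\tau(1-\gamma/n)$ in case (N2). Therefore
$$b_t(D)u_t=e^{\beta t}K*f(u_t),\qquad b_t(\xi)=\frac{m(e^{-tE}\xi)}{m(\xi)}.\tag{5}$$
Since $\kappa$ is bounded and continuous, $(1-b_t)/t\to\kappa$ boundedly and pointwise as $t\to0$. Hence
$$\|u_t-u\|_2\le\|f(u_t)-f(u)\|_2+C|t| .$$

Outside a large fixed ball, the $L^2$ norm of $f(u_t)-f(u)$ is at most $\frac12\|u_t-u\|_2$ for small $t$, by the properties of $f'$ above. Inside the ball it is $O(|t|)$, because $f(u)$ is smooth. Thus $\|u_t-u\|_2=O(|t|)$, and $(u_t-u)/t$ converges weakly in $L^2$ to $Z=Ex\cdot\nabla u$. Differentiating (5) gives
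$$Z-K*(f'(u)Z)=\kappa(D)u+\beta u.\tag{6}$$

Differentiating $P(u_t)=e^{-(\tau+\beta)t}P(u)$ gives $(p+1)\langle Z,f(u)\rangle=-(\tau+\beta)P(u)$. Pairing (6) with $f(u)=m(D)u$, we find
$$\langle\kappa(D)u,m(D)u\rangle=\Big(\frac{p-1}{p+1}(\tau+\beta)-\beta\Big)P(u)=\tau\theta\,\|u\|_{\mathcal H}^2 .$$
This is the first identity.

For the second, $\langle u,m(D)v\rangle=\langle f'(u)u,v\rangle=p\langle m(D)u,v\rangle$, so this quantity vanishes. Pairing (6) with $m(D)v$ then gives $\langle\kappa(D)u,m(D)v\rangle=0$. ∎

Since $\kappa<1$, Lemma 3 proves the nonexistence statement in Theorem 1. **From now on we assume $\tau\theta<1$.**

**Lemma 4 (iteration).** *Let $0\le w_0\in\mathcal H$ with $\|w_0\|_{\mathcal H}=1$, and define*
$$w_{k+1}=\lambda_k^{-1}K*f(w_k),\qquad\lambda_k=\|K*f(w_k)\|_{\mathcal H}.$$
*There are points $a_k$ such that a subsequence of $w_k(\cdot+a_k)$ converges weakly in $\mathcal H$ to a positive multiple of a positive solution $U$, and $\mathcal R(U)\ge\mathcal R(w_0)$. If $\hat w_k\ge0$ for all $k$, one can take $a_k=0$.*

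*Proof.* The functional $P$ is convex. In case (N2) this holds because $\hat V>0$, so that $f'(u)\ge0$. Hence
$$P(w_{k+1})-P(w_k)\ge(p+1)\langle f(w_k),w_{k+1}-w_k\rangle=\tfrac{p+1}2\lambda_k\|w_{k+1}-w_k\|_{\mathcal H}^2 .$$
By the Cauchy–Schwarz inequality and (4), $P(w_k)\le\lambda_k\le C$. So $P(w_k)$ is nondecreasing, $\lambda_k\ge P(w_0)>0$, and $\|w_{k+1}-w_k\|_{\mathcal H}\to0$. Also $\|w_k\|_q\ge c>0$.

Let $\Pi_R$ be the Fourier projection onto $\{|\xi|\le R\}$. The functions $(1-\Pi_R)w_k$ are $O(R^{-\sigma/2})$ in $L^2$ and bounded in $\mathcal H\subset L^{\tilde q}$. So for a large fixed $R$ we have $\|\Pi_Rw_k\|_q\ge c/2$. Interpolating with $L^2$ gives $\|\Pi_Rw_k\|_\infty\ge c'>0$. Let $a_k$ be a maximum point of $|\Pi_Rw_k|$. If $\hat w_k\ge0$, the origin is such a point.

Along a subsequence, $\lambda_k\to\lambda$ and $\tilde w_k=w_k(\cdot+a_k)\rightharpoonup w\ge0$. We have $w\ne0$ because $|\Pi_Rw(0)|\ge c'$. Moreover $\tilde w_k\to w$ in $L^q_{\rm loc}$ and $W(\tilde w_k)\rightharpoonup W(w)$ in $L^{1/\theta}$. Thus $f(\tilde w_k)\rightharpoonup f(w)$ in $L^{q'}$, and $\lambda w=K*f(w)$. By Lemma 2, $U=\lambda^{-1/(p-1)}w$ is a positive solution. Finally,
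$$\mathcal R(U)=\lambda\|w\|_{\mathcal H}^{1-p}\ge\lambda\ge\mathcal R(w_0).\qquad∎$$

## 3. The comparison relation

For a locally integrable kernel $F$ on $\mathbb R^n\times\mathbb R^n$, write $F\succeq0$ if
$$\iint\overline{\varphi(x)}F(x,y)\varphi(y)\,dx\,dy\ge0$$
for all bounded, compactly supported, complex $\varphi$. These kernels form a convex cone, closed under weak $L^1_{\rm loc}$ limits. We use three standard facts.

**(K1)** If $F,G\succeq0$ and $G$ is continuous, then the pointwise product satisfies $FG\succeq0$. Indeed, by Mercer's theorem, on each closed ball $G$ is a uniform limit of sums $\sum_jg_j(x)\overline{g_j(y)}$.

**(K2)** If $F\in L^1$ or $F\in L^2$, then $F\succeq0$ if and only if $\hat F(\xi,-\eta)\succeq0$. This follows from Parseval's identity.

**(K3)** If $F,G\succeq0$ and $|F|*|G|$ is locally integrable, then $F*G\succeq0$, where the convolution is in $\mathbb R^{2n}$. For $F,G\in L^1$ this follows from (K1) and (K2). In general, multiply both kernels by $1_{\{|x|<R\}}1_{\{|y|<R\}}$ and use dominated convergence.

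For locally integrable $u,w$, define
$$[u,w](x,y)=u(x+y)\,w(x-y),\qquad u\prec w\iff[u,w]\succeq0 .$$
We do not assume that $\prec$ is reflexive or transitive. A change of variables gives
$$[u,w]*[u',w']=2^{-n}[u*u',w*w'],\qquad\widehat{[u,w]}(2\xi,-2\eta)=2^{-n}\hat u(\xi-\eta)\hat w(\xi+\eta).\tag{7}$$

**Lemma 5.** *Let $u\prec w$. Assume that all functions and convolutions below are nonnegative and locally integrable.*

(a) *$u(\cdot-a)\prec w$ for every $a$, and $\mu*u\prec w$ for every $\mu\ge0$.*

(b) *If $u'\prec w'$ and $u',w'$ are continuous, then $uu'\prec ww'$.*

(c) *If $g\prec g$, then $g*u\prec g*w$.*

*Proof.* For (a), shift both $x$ and $y$ by $a/2$, and then integrate against $\mu(a)\,da$. Part (b) is (K1). Part (c) follows from (K3) and (7). ∎

**Lemma 6.** *For every Lévy symbol $\psi$ and all $\omega,r>0$,*
$$(\omega+\psi)^{-r}\prec(\omega+\psi)^{-r}.$$

*Proof.* Write $e^{-t\psi(\xi)}=\int\cos(z\cdot\xi)\,\rho_t(dz)$ with $\rho_t$ a probability measure. Then
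$$e^{-t\psi(\xi+\eta)}+e^{-t\psi(\xi-\eta)}=2\int\cos(z\cdot\xi)\cos(z\cdot\eta)\,\rho_t(dz)\succeq0 .$$
Next use the formula
$$\log(1+\psi/\omega)=\lim_{\delta\to0}\int_\delta^\infty(1-e^{-t\psi})e^{-\omega t}\,\frac{dt}t .$$
It shows that $[(\omega+\psi)^{-r},(\omega+\psi)^{-r}]$ is a bounded pointwise limit of positive multiples of the kernels
$$\exp\Big(r\int_\delta^\infty\big(e^{-t\psi(\xi+\eta)}+e^{-t\psi(\xi-\eta)}\big)e^{-\omega t}\,\frac{dt}t\Big).$$
These are $\succeq0$ by (K1) and the exponential series. ∎

By (K2) and (7), Lemma 6 gives $K_\omega\prec K_\omega$. Applied to $(\omega+|x|^2)^{-\gamma/2}$ with $\omega\to0$, it gives $V\prec V$. Lemma 5 now yields the basic invariance
$$u\prec w\quad\Longrightarrow\quad f(u)\prec f(w)\quad\Longrightarrow\quad K*f(u)\prec K*f(w).\tag{8}$$
Here $u,w$ are bounded, continuous and nonnegative, and in case (N2) also square integrable. In case (N1), the first implication uses that $p$ is an integer.

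Let
$$\mathcal C=\{w\in\mathcal H\cap L^1\cap C_b:\ w\ge0,\ \hat w\ge0,\ w\ne0\}.$$
The map $w\mapsto K*f(w)$ preserves $\mathcal C$, since products and convolutions preserve nonnegativity of the Fourier transform. The next lemma provides a starting point for the iteration.

**Lemma 7.** *For $i=1,2$, let $u_i\ge0$ be bounded and satisfy $u_i=K_2*(h_iu_i)$, where $h_i\in C_b^\infty$ and $h_i\ge1$. Then there is $w_0\in\mathcal C$ with $u_1\prec w_0$ and $u_2\prec w_0$.*

*Proof.* Choose $\varepsilon>0$ so small that $\mu_i=(1-\varepsilon\Delta)^nh_i\ge0$ for $i=1,2$. Let $g$ be the Bessel kernel with $\hat g=(1+\varepsilon|\xi|^2)^{-n}$. It is positive, bounded, continuous and integrable. By Lemma 6 and (K2), $g\prec g$. By Lemma 5(a), $h_i=\mu_i*g\prec g$.

Define $z_1=K_2$ and $z_{j+1}=K_2*(gz_j)$. Lemma 5(a) gives $u_i=(h_iu_i)*K_2\prec z_1$. If $u_i\prec z_j$, then $h_iu_i\prec gz_j$ by (b), and so $u_i\prec z_{j+1}$ by (c).

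Each $z_j$ is nonzero, with $\hat z_j\ge0$ and $0\le z_j\le C^jK_2^{*j}$. For large $j$ we have $\hat K_2^{\,j}\in L^1$, so $z_j\in L^1\cap L^\infty$. Then $w_0=z_{j+1}$ belongs to $\mathcal C$. ∎

The following rigidity statement will give both uniqueness and nondegeneracy.

**Lemma 8.** *Let $F,G\in L^2(\mathbb R^{2n})$ with $F,G\succeq0$. Then*
$$I(F,G)=\iint\big(\kappa(\xi+\eta)-\kappa(\xi-\eta)\big)F(\xi,\eta)\overline{G(\xi,\eta)}\,d\xi\,d\eta\ \ge0 .$$
*If $I(F,G)=0$, then*
$$F(\xi,\eta)G(\eta,\zeta)=F(\xi,-\eta)G(-\eta,\zeta)\quad\text{for a.e. }(\xi,\eta,\zeta).\tag{9}$$

*Proof.* Regard $F$ and $G$ as nonnegative Hilbert–Schmidt operators, and let $S_z$ be multiplication by $\sin(z\cdot\xi)$. By Lemma 1,
$$\kappa(\xi+\eta)-\kappa(\xi-\eta)=2\int\sin(z\cdot\xi)\sin(z\cdot\eta)J(z)\,dz .$$
Therefore, with operator products and operator square roots,
$$I(F,G)=2\int\operatorname{tr}(S_zFS_zG)\,J(z)\,dz=2\int\|F^{1/2}S_zG^{1/2}\|_{\rm HS}^2\,J(z)\,dz\ge0 .$$

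Suppose $I(F,G)=0$. Since $J>0$, we get $FS_zG=0$ for a.e. $z$. So for a.e. $(\xi,\zeta)$, the integrable function $\eta\mapsto F(\xi,\eta)G(\eta,\zeta)$ has vanishing sine transform. It is therefore even. ∎

## 4. Uniqueness

Lemma 4 shows that a positive solution exists. Let $u_1,u_2$ be any two positive solutions.

**Step 1: a common comparison solution.** By Lemma 2, we may apply Lemma 7 with $h_i=1+W(u_i)$. Normalize the resulting $w_0$ and run the iteration of Lemma 4. All $w_k$ lie in $\mathcal C$. Since $u_i=K*f(u_i)$, (8) gives $u_i\prec w_k$ for every $k$. Passing to the weak limit with $a_k=0$, we obtain a positive solution $Q$ such that
$$u_1\prec Q,\qquad u_2\prec Q,\qquad\hat Q\ge0 .$$
Since $Q$ and $\hat Q$ are real, $Q$ is even.

**Step 2: $\hat Q>0$.** The function $\hat Q$ is continuous, $\hat Q(0)>0$, and
$$m\hat Q=(2\pi)^{-n}\,\widehat{W(Q)}*\hat Q .$$
Here $\widehat{W(Q)}$ is nonnegative and integrable, and it is positive on some ball $B_\delta$ about the origin. So the set $\Omega=\{\hat Q>0\}$ satisfies $\Omega+B_\delta\subset\Omega$. Hence $\Omega=\mathbb R^n$.

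**Step 3: each $u_i$ is a translate of $Q$.** Let $u=u_i$, and set
$$F(\xi,\eta)=\hat u(\xi-\eta)\hat Q(\xi+\eta),\qquad G(\xi,\eta)=(m\hat u)(\xi-\eta)\,(m\hat Q)(\xi+\eta).$$
These kernels are continuous and square integrable. We have $u\prec Q$ and, by (8), $f(u)\prec f(Q)$. So $F,G\succeq0$ by (K2) and (7).

The value of $I$ is unchanged if $\kappa$ is replaced by $\kappa-\tau\theta$. In the variables $\xi\pm\eta$ the integral factorizes, and Lemma 3 gives
$$2^nI(F,G)=\mathcal B(Q,Q)\int m|\hat u|^2-\mathcal B(u,u)\int m\hat Q^2=0 .$$
Thus (9) holds, and by continuity it holds everywhere.

Take $\zeta=\eta$ in (9). Since $G(\eta,\eta)=\hat u(0)(m\hat Q)(2\eta)>0$, we obtain $F(\xi,\eta)=c(\eta)F(\xi,-\eta)$ with $c(\eta)$ independent of $\xi$. In terms of $\rho=\hat u/\hat Q$, this reads
$$\rho(\xi-\eta)=c(\eta)\rho(\xi+\eta).$$
Equivalently, $\rho(\xi+h)=c(-h/2)\rho(\xi)$ for all $\xi,h$. Evaluating at $\xi=0$ identifies $c$, and we get
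$$\rho(0)\,\rho(\xi+h)=\rho(\xi)\,\rho(h).$$

Now $\rho(0)>0$ and $\rho(-\xi)=\overline{\rho(\xi)}$, so taking $h=-\xi$ gives $|\rho|=\rho(0)$. Thus $\rho/\rho(0)$ is a continuous character $e^{-ia\cdot\xi}$, and $u=\rho(0)Q(\cdot-a)$. Equation (2) forces $\rho(0)=1$.

This proves parts 1 and 2 of Theorem 1. By Lemma 5(a), we have also shown that
$$Q\prec Q.\tag{10}$$

**Step 4: maximizers.** The Lévy representation of $\psi$ gives $\||w|\|_{\mathcal H}\le\|w\|_{\mathcal H}$. For $w\neq0$, start Lemma 4 from a multiple of $|w|$. By uniqueness,
$$\mathcal R(w)\le\mathcal R(|w|)\le\mathcal R(Q).$$
So $Q$ is a maximizer.

If $w$ is any maximizer, then $|w|$ is one too, with the same norm. After multiplication by a constant, their Euler–Lagrange equations are $w=K*(W(|w|)w)$ and $|w|=K*f(|w|)$. Hence $|w|$ is a translate of $Q$, and $K>0$ forces $w$ to have one sign. This proves part 3.

## 5. Nondegeneracy

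The second variation of $\mathcal R$ at its maximizer $Q$ gives
$$\langle Lv,v\rangle\ge0\qquad\text{for all }v\in\mathcal H\text{ with }\langle v,Q\rangle_{\mathcal H}=0.\tag{11}$$
Since $\langle LQ,Q\rangle=-(p-1)P(Q)<0$, the Morse index is one. Differentiating (2) shows that $\partial_jQ\in\ker L$.

Every $v\in\ker L$ satisfies $m(D)v\in L^2$. Since $L$ is real and commutes with $x\mapsto-x$, it suffices to consider real $v\in\ker L$ that are odd or even.

### 5.1. Odd elements of the kernel

Let $\Lambda$ be the symmetric $(p+1)$-linear form with $\Lambda(u,\dots,u)=\int uf(u)$. Then
$$\langle f(Q),v\rangle=\Lambda(v,Q,\dots,Q),\qquad\langle f'(Q)v,v\rangle=p\Lambda(v,v,Q,\dots,Q).$$
In Fourier variables,
$$\Lambda(u_0,\dots,u_p)=(2\pi)^{-n}\int\prod_{j=0}^p\hat u_j(\xi_j)\,d\mu ,$$
where $\mu$ is a permutation-invariant measure with positive density on the subspace $\{\xi_0+\dots+\xi_p=0\}$. The density is constant in case (N1), and proportional to $\sum_{j=1}^3|\xi_0+\xi_j|^{\gamma-n}$ in case (N2).

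Set $d\mu_Q=\prod_j\hat Q(\xi_j)\,d\mu$. Equation (2) says that each marginal of $\mu_Q$ is $m\hat Q^2\,d\xi$.

If $v\in\mathcal H$ is odd, then $\hat v=ih\hat Q$ with $h$ real, odd and in $L^2(m\hat Q^2d\xi)$. Consequently
$$(2\pi)^n\langle Lv,v\rangle=\int\big(h(\xi_0)^2+p\,h(\xi_0)h(\xi_1)\big)\,d\mu_Q=\frac1{p+1}\int\Big(\sum_{j=0}^ph(\xi_j)\Big)^2d\mu_Q .$$
If $Lv=0$, then since $\hat Q>0$,
$$h(\xi_1+\dots+\xi_p)=h(\xi_1)+\dots+h(\xi_p)\quad\text{a.e.}$$
The function $h$ is locally integrable. Differentiating in $\xi_1$ and $\xi_2$ in the sense of distributions shows that its Hessian vanishes. Being odd, $h$ is linear. Thus $v\in\operatorname{span}\{\partial_jQ\}$.

### 5.2. Even elements of the kernel

**Step 1: an operator that preserves the cone.** Write $f'(Q)=M_1+\dots+M_p$ as follows. In case (N1), each $M_i$ is multiplication by $W(Q)$. In case (N2), $M_1$ is multiplication by $W(Q)$, and $M_2v=M_3v=Q\,V*(Qv)$. Each $M_i$ is bounded, self-adjoint, nonnegative and injective, and $M_iQ=f(Q)$.

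On real $L^2$, put
$$T_i=m(D)^{-1/2}M_i\,m(D)^{-1/2},\qquad T=\sum_iT_i,\qquad\phi=m(D)^{1/2}Q .$$
Then $T_i\phi=\phi$ and $\ker(T-1)=m(D)^{1/2}\ker L\subset\phi^\perp$. By (11), $0\le T\le1$ on $\phi^\perp$.

Identify $g\otimes g'$ with the kernel $[g,g']$. Up to a constant factor, this is an isometry of $L^2\otimes L^2$ onto $L^2(\mathbb R^{2n})$. Define
$$\mathcal T=\sum_{i=1}^pT_i\otimes T_i .$$
This operator preserves the cone $\{X\succeq0\}$, because each of its building blocks does:

* In Fourier variables, $m(D)^{-1/2}\otimes m(D)^{-1/2}$ is multiplication by $[m^{-1/2},m^{-1/2}]$. This kernel is $\succeq0$ by Lemma 6, so (K1) and (K2) apply.
* $M_1\otimes M_1$ is multiplication by $[W(Q),W(Q)]$, which is $\succeq0$ by (10) and Lemma 5.
* In case (N2), $(M_2\otimes M_2)X=2^n[Q,Q]\cdot\big([V,V]*([Q,Q]X)\big)$, so (K1) and (K3) apply. The integrability needed in (K3) holds because $Q>0$ and $M_2\otimes M_2$ is a bounded operator with a nonnegative integral kernel.

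**Step 2: the top eigenspace on antisymmetric tensors.** Exchanging the two tensor factors corresponds to $y\mapsto-y$. So the space $\mathcal A$ of antisymmetric tensors consists of the kernels that are odd in $y$. Equivalently, it consists of the Hilbert–Schmidt operators that annihilate even functions.

Write $\phi\wedge g=[\phi,g]-[g,\phi]$. There is an orthogonal, $\mathcal T$-invariant decomposition
$$\mathcal A=\{\phi\wedge g:g\perp\phi\}\ \oplus\ \big(\mathcal A\cap(\phi^\perp\otimes\phi^\perp)\big).$$
On the first summand, $\mathcal T(\phi\wedge g)=\phi\wedge Tg$. For $X\ne0$ in the second,
$$\langle X,\mathcal TX\rangle<\langle X,(T\otimes T)X\rangle\le\|X\|^2,$$
because each $T_i\otimes T_j$ with $i\ne j$ is nonnegative and injective. Hence, for $X\in\mathcal A$,
$$\langle X,\mathcal TX\rangle\le\|X\|^2,\quad\text{with equality exactly when }X=\phi\wedge g\text{ for some }g\in\ker(T-1).\tag{12}$$

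**Step 3: reduction to a positive semidefinite kernel.** Let $v\in\ker L$ be even, and set $X=\phi\wedge m(D)^{1/2}v$. Since $\phi$ and $v$ are even, $X(x,y)=X(y,x)$. So $X$ is a self-adjoint Hilbert–Schmidt operator.

Let $X=X_+-X_-$ be its spectral decomposition into positive and negative parts. Both parts vanish on $\ker X$, which contains the even functions. So $X_\pm\in\mathcal A$. By Step 1, $\langle X_+,\mathcal TX_-\rangle\ge0$, and therefore
$$\|X_+\|^2+\|X_-\|^2=\langle X,\mathcal TX\rangle\le\langle X_+,\mathcal TX_+\rangle+\langle X_-,\mathcal TX_-\rangle .$$
By (12), $X_\pm=\phi\wedge m(D)^{1/2}v_\pm$ for some $v_\pm\in\ker L$.

**Step 4: rigidity.** Apply $m(D)^{-1/2}\otimes m(D)^{-1/2}$ to $X_+$ and pass to Fourier variables. This gives
$$F(\xi,\eta)=\hat Q(\xi-\eta)\hat v_+(\xi+\eta)-\hat v_+(\xi-\eta)\hat Q(\xi+\eta)\succeq0 .$$
By (8) and (10), also
$$G(\xi,\eta)=(m\hat Q)(\xi-\eta)\,(m\hat Q)(\xi+\eta)\succeq0 .$$
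Replace $\kappa$ by $\kappa-\tau\theta$ in $I(F,G)$ and use the variables $\xi\pm\eta$. Each of the four resulting products contains a factor $\mathcal B(Q,Q)$ or $\mathcal B(v_+,Q)$. By Lemma 3, $I(F,G)=0$, so (9) holds.

However, $F(\xi,\eta)$ is odd in $\eta$, while $G(\eta,\zeta)$ is even in $\eta$ and strictly positive. So (9) forces $F=0$, that is, $X_+=0$. The same argument gives $X_-=0$. Thus $X=0$, and since $m(D)^{1/2}v\perp\phi$, we conclude that $v=0$.

This completes the proof of Theorem 1. ∎

## 6. Proof of the Liouville theorem

Let $u\ge0$ be bounded with $Au=u^p$. Then $u=K*(u+u^p)$.

**Step 1: $u\in C_b^\infty$.** Split $\psi=\psi_1+\psi_2$, where the bounded symbol $\psi_2$ contains the jumps with $|z|>1$. The symbol $\psi_1$ is smooth, has polynomially bounded derivatives, and satisfies $\psi_1\ge c|\xi|^\sigma-C$. So $k_1$ is a Schwartz function convolved with a probability measure, and $\nabla k_1\in L^1$.

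By scaling, $\|k_t(\cdot+z)-k_t\|_1\le C|t^{-E}z|^\delta$ for $0<\delta<1$. Choosing $\delta\max_je_j<1$ and integrating in $t$, we get
$$\|K(\cdot+z)-K\|_1\le C|z|^\delta .$$
Convolution with $K$ therefore gains $\delta$ derivatives in the Hölder–Zygmund scale. Iterating $u=K*(u+u^p)$ gives $u\in C_b^\infty$.

**Step 2: if $w\in\mathcal C$ and $u\prec w$, then $u\prec K*w^p$.** Put $w'=K*w^p$. By (8), $K*u^p\prec w'$. Iterating the equation gives
$$u=\sum_{j=1}^kK^{*j}*u^p+K^{*k}*u .$$
Each term of the sum is $\prec w'$, by Lemma 5(a).

The remainders $K^{*k}*u$ decrease to a bounded function $h\ge0$ with $h=K*h$. The Choquet–Deny theorem [CD] says that a bounded continuous solution of $h=\mu*h$, with $\mu$ a probability measure, is periodic under the support of $\mu$. Since $K>0$, $h$ is constant. Then $h\prec w'$, because $\widehat{w'}\ge0$. Summing, we get $u\prec w'$.

**Step 3: $u\prec Q$.** We have $u=K_2*((2+u^{p-1})u)$. So Lemma 7 gives $w_0\in\mathcal C$ with $u\prec w_0$. By Step 2, $u\prec w_k$ for all the iterates in Lemma 4. In the limit, $u\prec U$ for a positive solution $U$ of (2) with $\hat U\ge0$. By Theorem 1, $U$ is a translate of $Q$, and $\hat U\ge0$ forces $U=Q$.

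**Step 4: scaling.** For each $t>0$, the function $t^{1/(p-1)}u(t^E\cdot)$ is also a bounded nonnegative solution. Step 3 gives $u(t^E\cdot)\prec Q$, or equivalently $u\prec Q(t^{-E}\cdot)$. Letting $t\to\infty$, we obtain $u(x+y)\succeq0$. In particular,
$$u(x+y)\le\sqrt{u(2x)u(2y)}\le\tfrac12\big(u(2x)+u(2y)\big).$$
So $u$ is convex. A bounded convex function on $\mathbb R^n$ is constant, and then $u^p=Au=0$. ∎
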